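\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathrm{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cross}{\mathrm{Cross}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Bad}{\mathrm{Bad}}

\begin{document}

\title[A universal scaling limit for strongly correlated percolation]{The correlation length exponent\\and a universal scaling limit\\for strongly correlated Gaussian percolation}
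\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the excursion sets of smooth planar Gaussian fields whose kernel decays like $|x|^{-\beta}$. For all $\beta$ in an interval $(1,\beta_0]$, and for a class of kernels containing $(1+|x|^2)^{-\beta/2}$, we prove that (i) critical and near-critical crossing probabilities converge at large scales, to limits that depend on the kernel only through $\beta$, (ii) the correlation length exponent is $\nu=1/(\beta-1)$, as predicted by Weinrib and Halperin, and (iii) the critical limit is M\"obius invariant. The proofs use no exact solvability.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be the white noise on $\R^2$ and let $g\in L^2(\R^2)$ be a smooth isotropic function. The \textit{Gaussian field with kernel} $g$ is
\[ f=g\star W . \]
It is the high intensity limit of the centred and rescaled shot noise field with the same kernel. Under mild conditions its excursion sets $\{f\le\ell\}$ percolate if $\ell>0$ and do not if $\ell<0$ \cite{mv20,mrv23}. This paper is about their large-scale geometry at and near the critical level $\ell=0$.

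\smallskip
There are two basic predictions. The first concerns the \textit{near-critical window}, the range of levels over which the probability of crossing a rectangle of size $R$ passes from nearly zero to nearly one. Its width should be $R^{-1/\nu}$, where $\nu$ is the \textit{correlation length exponent}. Lachi\`eze-Rey and Muirhead, who used bounds on this window to locate the critical level of shot noise fields, suggested \cite[Remark 2.4]{lm21} that for kernels decaying like $|x|^{-\beta}$,
\begin{equation}\label{e:conj}
1/\nu=\min\{\beta-1,\,3/4\}.
\end{equation}
This is the extended Harris criterion of Weinrib and Halperin \cite{wh83,w84}. The second prediction is \textit{universality}: crossing probabilities should converge as $R\to\infty$, and the limit should not depend on the local details of $g$. For $\beta>7/4$ the limit should be that of Bernoulli percolation, while each $\beta\in(1,7/4)$ should give a new universality class.

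\smallskip
We prove both predictions for an interval of exponents $\beta\in(1,\beta_0]$, and show that the new critical limits are invariant under M\"obius transformations.

\subsection{The scaling limit and the correlation length exponent}
We work with the following regularisations of the power law $|x|^{-\beta}$, where $1<\beta\le 3/2$.

\begin{assumption}\label{a:1}
The kernel is $g=\phi\star|\cdot|^{-\beta}$, where $\phi$ is a smooth isotropic probability density on $\R^2$ such that $\phi(x)+|\nabla\phi(x)|=O(|x|^{-5/2})$ as $|x|\to\infty$.
\end{assumption}

\begin{remark}[Examples]
The kernel $g(x)=(1+|x|^2)^{-\beta/2}$ is of this form, with $\phi$ proportional to $(1+|x|^2)^{\beta/2-2}$. This is the identity satisfied by the extremisers of the Hardy--Littlewood--Sobolev inequality \cite{l83}. One can also take any smooth, isotropic, compactly supported density $\phi$.
\end{remark}

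A \textit{quad} $Q$ is the image of $[-1,1]^2$, with its four sides marked, under a smooth embedding $\Psi$ of a neighbourhood of $[-1,1]^2$ into $\R^2$. For a finite family $\Q=(Q_1,\dots,Q_m)$ of quads, $\cross_\ell(\Q)$ is the event that each $Q_i$ contains a path in $\{f\le\ell\}$ from its left side to its right side. The probabilities of these events determine the joint law of all crossings, which is how scaling limits of planar percolation are usually described \cite{ss11}.

\begin{theorem}[Existence and universality of the scaling limit]\label{t:limit}
There is an absolute constant $\beta_0>1$ with the following property. Let $\beta\in(1,\beta_0]$ and let $g$ satisfy Assumption \ref{a:1}. Then for every finite family of quads $\Q$ and every $\ell\in\R$ the limit
\[ p_\beta(\Q,\ell)=\lim_{R\to\infty}\P\big[\cross_{\ell R^{1-\beta}}(R\Q)\big] \]
exists, and it depends on $g$ only through $\beta$.
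\end{theorem}

Following \cite{lm21}, we say that $f$ has a \textit{near-critical window of size} $w=w(R)>0$ if $\P[\cross_{w(R)}(RQ)]\to1$ and $\P[\cross_{-w(R)}(RQ)]\to0$ for every rectangle $Q$.

\begin{theorem}[Correlation length exponent]\label{t:nu}
In the setting of Theorem \ref{t:limit}, the function $\ell\mapsto p_\beta(\Q,\ell)$ is continuous, takes values in $(0,1)$, and tends to $0$ and $1$ as $\ell\to-\infty$ and $\ell\to+\infty$ respectively. Hence $f$ has a near-critical window of size $w$ if and only if $w(R)R^{\beta-1}\to\infty$. That is,
\[ \nu=\frac1{\beta-1}. \]
\end{theorem}

It follows at once from Theorem \ref{t:limit} that the critical limit $p_\beta(\cdot,0)$ is invariant under isometries and dilations. It has a further symmetry. We identify $\R^2$ with $\mathbb{C}$.

\begin{theorem}[M\"obius invariance]\label{t:mob}
Let $\beta\in(1,\beta_0]$ and let $M$ be a M\"obius transformation whose pole lies in the unbounded component of the complement of $Q_1\cup\dots\cup Q_m$. Then $p_\beta(M\Q,0)=p_\beta(\Q,0)$.
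\end{theorem}

\begin{remark}
Our $\beta_0$ depends on Russo--Seymour--Welsh constants and is very close to $1$. We do not prove \eqref{e:conj} for $\beta>\beta_0$. We also do not obtain a formula for $p_\beta$, or invariance under general conformal maps.
\end{remark}

\begin{question}
Do Theorems \ref{t:limit}--\ref{t:mob} hold for all $\beta<7/4$? Do they hold for the compensated shot noise field with kernel $g$ at a fixed intensity?
\end{question}

\subsection{Earlier work}
Box-crossing estimates and sharp thresholds for smooth planar Gaussian fields were developed in \cite{bg17,mv20,mrv23}. In particular \cite{mv20} gives polynomial bounds on the window for $\beta>2$, with exponents that do not match. For strongly correlated fields, Muirhead and Severo \cite{ms24} found the decay rate of connection probabilities at a fixed subcritical level, which is consistent with \eqref{e:conj}, and Muirhead \cite{m24} proved sharpness of the phase transition. The inequality $1/\nu\le\beta-1$ is a standard consequence of the Cameron--Martin theorem, so the content of Theorem \ref{t:nu} is the reverse inequality. The Weinrib--Halperin value of $\nu$ was established for the free field on metric graphs by Drewitz, Pr\'evost and Rodriguez \cite{dpr23}, using exact formulae for that model.

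\smallskip
Scaling limits are known for site percolation on the triangular lattice \cite{s01} and for the level lines of the discrete free field \cite{ss09}, and a recent preprint \cite{oai26} treats Voronoi percolation. To our knowledge, neither the existence of a scaling limit nor the value of $\nu$ was previously known for any field of the form $g\star W$ with $g$ smooth.

\subsection{Remarks on the proof}
The least level at which a quad is crossed is the height of a saddle point. If we deform $\phi$, this level moves at a rate equal to the deformation of the field at the saddle. The rate is of order one, whereas the window has width $R^{1-\beta}$. Universality therefore requires the rate to have mean $o(R^{1-\beta})$.

\smallskip
We obtain this from a sign-reversing involution. Four arms of alternating signs leave the saddle. If at some scale they pass through a standard configuration, which we call a \textit{gate}, then we can replace $f(z)$ by $-f(\bar z)$ inside the gate. This preserves the saddle and reverses the rate. A gate can be inserted at most scales at bounded cost, so only a proportion $R^{-c}$ of saddles is left unpaired. The key point is that $c$ stays bounded below as $\beta\downarrow1$, so that the gain $R^{-c}$ eventually beats the loss $R^{\beta-1}$.

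\smallskip
Several ingredients are adapted from elsewhere. The window is bounded with the OSSS inequality \cite{osss05}, which was applied to Gaussian fields in \cite{mv20,m24}, and an interface exploration as in \cite{ss10}. Four-arm events are bounded by counting clusters, as in \cite{akn87,bn21}. Gates play the role of the separated arms and couplings of \cite{k87,gps13}. They are counted as in Kesten's pattern theorem \cite{k63}, and created by Cameron--Martin shifts in good annuli, in the spirit of Gwynne and Miller \cite{gm21}.

\subsection{Overview of the rest of the paper}
Section \ref{s:proof} deduces the theorems from three intermediate propositions. Section \ref{s:prelim} collects properties of the underlying fractional Gaussian field. The three propositions are then proved in Sections \ref{s:window}, \ref{s:clean} and \ref{s:gates}.

\section{The scaling limit}\label{s:proof}

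In this section we prove Theorems \ref{t:limit}--\ref{t:mob}, assuming Propositions \ref{p:window}--\ref{p:irr} below.

\subsection{Kernels and thresholds}
Set $a=\beta-1$, and assume throughout that $0<a\le1/100$. Let $h$ be the centred generalised Gaussian field with covariance $(2a)^{-1}|x-y|^{-2a}$. For each $\rho>0$ the field $\rho^ah(\rho\,\cdot)$ has the same law as $h$. The convolution of $|\cdot|^{-\beta}$ with itself is a multiple of $|\cdot|^{-2a}$, so $g\star W$ has the law of $\phi\star h$ up to a factor depending only on $\beta$. From now on we take
\[ f=\phi\star h. \]

We write $B(z,r)$ for the open disc and $\A(z;r,r')$ for the closed annulus centred at $z$, omitting $z$ when $z=0$. A \textit{circuit} in an annulus is a simple loop surrounding its hole. We fix a smooth isotropic probability density $q$ supported in $B(1/10)$.

\smallskip
For $\eps>0$ let $\M_k$ be the convex set of smooth isotropic probability densities $\phi$ supported in $B(\eps^k)$ with $\|\phi\|_{C^1}\le\eps^{-30}$. If $\phi\in\M_{k+l}$ and $\eps^l\le\rho\le1$, then $\rho^af(\rho\,\cdot)$ is the field associated with $\rho^2\phi(\rho\,\cdot)\in\M_k$. Statements involving $\M_k$ are asserted for all sufficiently small $\eps$, uniformly in $\phi$. How small $\eps$ must be may depend on $a$ and on all other fixed data. \textit{The constants themselves do not depend on $a$, $\eps$ or $\phi$, unless we say so.} An absolute constant depends on nothing.

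\smallskip
For a continuous function $F$ define the \textit{thresholds}
\[ T_F(Q)=\inf_\gamma\max_\gamma F,\qquad T_F(\Q)=\max_iT_F(Q_i), \]
where $\gamma$ ranges over left-right paths in $Q$. Then $\{T_f(\Q)<\ell\}\subset\cross_\ell(\Q)\subset\{T_f(\Q)\le\ell\}$. By planar duality $T_F(Q)$ is also the supremum of $\min_\gamma F$ over top-bottom paths. The law of $T_f(\Q)$ has a density bounded uniformly in $\phi\in\M_1$ (see Section \ref{s:cm}).

\smallskip
The map $F\mapsto T_F(\Q)$ is increasing, is $1$-Lipschitz in the sup-norm, and commutes with increasing homeomorphisms of $\R$. A real Lipschitz function on a separable Banach space is Gateaux differentiable almost everywhere for each Gaussian measure of full support \cite{p78}. A continuous stationary Gaussian field whose spectral density is positive on an open set has full support in $C(D)$ for every compact $D$. Hence $T(\Q)$ is almost surely differentiable at $F=f$, and its derivative is a probability measure $\mu$ on $\bigcup_iQ_i$:
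\[ T_{f+tv}(\Q)=T_f(\Q)+t\mu(v)+o(t)\qquad\text{for every continuous }v. \]
Taking $v=|f-T_f(\Q)|$ shows that $\mu$ is supported on $\{f=T_f(\Q)\}$.

\smallskip
Finally, for small $|u|$ let $Q^u=\Psi([-1-u,1+u]\times[-1+u,1-u])$, so that $T_F(Q^u)$ is non-decreasing in $u$. For $u\in\R^m$ let $\Q^u=(Q_i^{u_i})_{i\le m}$.

\subsection{The intermediate results}
The first proposition bounds the near-critical window, uniformly as $a\to0$. We subtract $h(q)$ because its variance diverges in this limit.

\begin{proposition}[Size of the window]\label{p:window}
There is an absolute $a_1>0$ with the following property. For each quad $Q$, annulus $A$ and $\delta>0$ there is a $K$ such that, for $a\le a_1$ and $\phi\in\M_1$, the following hold with probability at least $1-\delta$:
\begin{itemize}
\item $|T_f(Q)-h(q)|<K$;
\item $A$ contains a circuit in $\{f-h(q)<K\}$ and a circuit in $\{f-h(q)>-K\}$.
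\end{itemize}
\end{proposition}

\begin{proposition}[Continuity in the quad]\label{p:cont}
For $a\le a_1$, each quad $Q$ and each $\ell\in\R$,
\[ \lim_{\delta\to0}\limsup_{\eps\to0}\sup_{\phi\in\M_2}\P\big[T_f(Q^{-\delta})<\ell<T_f(Q^\delta)\big]=0. \]
\end{proposition}

The third proposition is the main step. In it $U=[-\delta,\delta]^m$ for a small fixed $\delta>0$, we write $T_u=T_f(\Q^u)$, and $\mu_u$ is the corresponding derivative.

\begin{proposition}[Irrelevance of the kernel]\label{p:irr}
There are absolute constants $a_0\in(0,a_1]$ and $c_0>0$ with the following property. Let $a\le a_0$ and $\phi\in\M_4$. Let $\psi$ be smooth, isotropic and supported in $B(\eps^4)$, with
\[ \smallint\psi=0,\qquad\|\psi\|_{L^1}\le L,\qquad\|\psi\|_{C^1}\le L\eps^{-30}, \]
and set $\xi=\psi\star h$. Let $\theta:\R^2\to\R$ be affine with coefficients bounded by $L$, and let $\Theta:\R\to\R$ be smooth with compactly supported derivative. Then
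\[ \Big|\int_U\E\big[\Theta'(T_u)\,\mu_u(\theta\xi)\big]\,du\Big|\le C\eps^{c_0}, \]
where $C$ depends only on $L,\Theta,m$ and on bounds for the maps $\Psi_i$ and their bi-Lipschitz constants.
\end{proposition}

\subsection{Proof of Theorems \ref{t:limit} and \ref{t:nu}}
We take $\beta_0=1+a_0$. In the rest of this section constants may depend on $a$, on $\delta$, on the quads, and on the densities from Assumption \ref{a:1}. Given $\ell$ and $\delta$, let $\Theta$ be a smooth non-increasing function equal to $1$ on $(-\infty,\ell-\delta]$ and to $0$ on $[\ell+\delta,\infty)$. Define the smoothed crossing probability
\[ S_\delta(\phi,\Q)=\frac1{|U|}\int_U\E\big[\Theta(T_{\phi\star h}(\Q^u))\big]\,du . \]
By Proposition \ref{p:cont} and the bound on the density of thresholds,
\begin{equation}\label{e:unsmooth}
\lim_{\delta\to0}\limsup_{\eps\to0}\sup_{\phi\in\M_4}\big|S_\delta(\phi,\Q)-\P[T_{\phi\star h}(\Q)\le\ell]\big|=0 .
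\end{equation}
Given $\phi_0,\phi_1\in\M_4$, we differentiate along the segment joining them and apply Proposition \ref{p:irr} with $\psi=\phi_1-\phi_0$ and $\theta=1$. This gives
\begin{equation}\label{e:compare}
|S_\delta(\phi_0,\Q)-S_\delta(\phi_1,\Q)|\le C\eps^{c_0}.
\end{equation}

Now let $\phi$ be as in Assumption \ref{a:1}. The rescaled field $R^af(R\,\cdot)$ has the law of $\phi_R\star h$, where $\phi_R=R^2\phi(R\,\cdot)$. Let $\tilde\phi$ be obtained by smoothly truncating $\phi$ to $B(R^{1/2})$ and normalising. The $L^1$ and $L^\infty$ norms of $\phi-\tilde\phi$ and of its gradient are at most $CR^{-1/4}$. By \eqref{e:var} below and Dudley's bound, the expected supremum of $|(\phi-\tilde\phi)\star h|$ on a ball of radius $CR$ is at most $CR^{-1/4}\sqrt{\log R}$. Hence for bounded $D$ and $R'\in[R,2R]$,
\begin{equation}\label{e:trunc}
\E\|\phi_{R'}\star h-\tilde\phi_{R'}\star h\|_{\infty,D}\le CR^{-1/5}.
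\end{equation}
Moreover $\tilde\phi_{R'}\in\M_4$ with $\eps=R^{-1/8}$, once $R$ is large. If $\phi'$ is a second density as in Assumption \ref{a:1}, then \eqref{e:compare} and \eqref{e:trunc} give
\[ |S_\delta(\phi_R,\Q)-S_\delta(\phi'_{R'},\Q)|\le CR^{-c}\qquad\text{for }R'\in[R,2R]. \]
These errors are summable over dyadic $R$. So $S_\delta(\phi_R,\Q)$ converges as $R\to\infty$, to a limit independent of $\phi$. Theorem \ref{t:limit} follows on letting $\delta\to0$, using \eqref{e:unsmooth}, \eqref{e:trunc} and the density bound.

\smallskip
The density bound also shows that $p_\beta(\Q,\cdot)$ is Lipschitz, and Proposition \ref{p:window} gives its limits at $\pm\infty$. By the Cameron--Martin inequality \eqref{e:cm} below, $p_\beta(\Q,\ell')\le C_{\ell,\ell'}\,p_\beta(\Q,\ell)^{1/2}$ for all $\ell,\ell'$, and the same holds for $1-p_\beta$. Thus $0<p_\beta<1$, which proves Theorem \ref{t:nu}. \qed

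\subsection{Proof of Theorem \ref{t:mob}}
Join the identity to $M$ by a smooth path $(M_s)_{s\in[0,1]}$ of M\"obius maps whose poles avoid the quads. Take $\ell=0$ and $\phi=\eps^{-8}q(\cdot/\eps^4)\in\M_4$. We bound the derivative of $S_\delta(\phi,M_s\Q)$ at a given $s$, and to do so we rename $M_s\Q$ as $\Q$.

\smallskip
Write $N_t=M_{s+t}M_s^{-1}$, so that $N_t(z)=z+tV(z)+O(t^2)$ for a complex polynomial $V$ of degree at most two. Put $\theta=\operatorname{Re}V'$. We have $T_f(N_t\Q^u)=T_{f\circ N_t}(\Q^u)$. Also, the identity $|N_tz-N_tw|^2=|N_t'(z)N_t'(w)||z-w|^2$ shows that $h^t=|N_t'|^a\,h\circ N_t$ has the law of $h$ on any fixed ball, for small $t$. Hence $\E[\Theta(T_{\phi\star h^t}(\Q^u))]$ is constant in $t$. Subtracting its derivative, we obtain
\[ \frac{d}{ds}S_\delta=\frac1{|U|}\int_U\E[\Theta'(T_u)\mu_u(\Xi)]\,du,\qquad \Xi=V\cdot\nabla f-\phi\star(V\cdot\nabla h+a\theta h). \]
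An integration by parts gives
\[ \Xi(z)=\int\Big(\operatorname{div}_y\big[\phi(y)\big(V'(z)y-\tfrac12V''y^2\big)\big]-a\phi(y)\theta(z-y)\Big)h(z-y)\,dy . \]
Since $\phi$ is isotropic, $\operatorname{div}(iy\phi)=0$. Therefore
\[ \Xi=\theta\,(\psi\star h)-a\theta f+\eps^4\,\psi'\star h, \]
where $\psi=\operatorname{div}(y\phi)$, and $\psi'$ has $L^1$-norm at most $C$ and $C^1$-norm at most $C\eps^{-12}$.

\smallskip
The first term contributes $O(\eps^{c_0})$ by Proposition \ref{p:irr}, and the third contributes $O(\eps)$ by Lemma \ref{l:sup} below. For the second, $\mu_u(\theta f)=T_u\,\mu_u(\theta)$, and $\E|T_u\Theta'(T_u)|\le C'\delta$ by the density bound, with $C'$ independent of $\delta$. We integrate over $s$, and let $\eps\to0$ and then $\delta\to0$. The result follows from \eqref{e:unsmooth} and Theorem \ref{t:limit} applied to the density $q$. \qed

\section{Properties of the fractional Gaussian field}\label{s:prelim}

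\subsection{Sup-norm bounds}
Splitting the covariance at distance $r$ gives
\begin{equation}\label{e:var}
\operatorname{Var}[h(\psi)]\le Ca^{-1}\|\psi\|_{L^1}\big(r^{-2a}\|\psi\|_{L^1}+r^{2-2a}\|\psi\|_\infty\big)\qquad\text{for all }r>0.
\end{equation}

\begin{lemma}\label{l:sup}
Fix $L$ and a bounded set $D$. If $\psi$ is smooth and supported in $B(1)$, with $\|\psi\|_{L^1}\le L$ and $\|\psi\|_{C^1}\le L\eps^{-30}$, then $\E[\|\psi\star h\|^2_{\infty,D}]^{1/2}\le\eps^{-20a}$ for small $\eps$.
\end{lemma}

\begin{proof}
By \eqref{e:var} with $r=\eps^{15}$, the standard deviation of $\psi\star h$ is at most $Ca^{-1/2}\eps^{-15a}$. By \eqref{e:var} with $r=1$, that of its gradient is at most $Ca^{-1/2}\eps^{-30}$. Dudley's bound and Gaussian concentration cost a further factor $C\sqrt{\log(1/\eps)}$.
\end{proof}

\subsection{Radial decomposition}
The field $h$ is not Markov, but it is a function of a Markov process indexed by the radius. This is the radial quantisation of a generalised free field, familiar in physics. Let $c_m=a(a+1)\cdots(a+m-1)/m!$ be the Taylor coefficients of $(1-z)^{-a}$. Let $(e_k)_{k\ge0}$ enumerate the non-zero functions among
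\[ \sqrt{c_mc_n/2a}\,\operatorname{Re}(z^m\bar z^n),\qquad\sqrt{c_mc_n/2a}\,\operatorname{Im}(z^m\bar z^n),\qquad m,n\ge0, \]
listed with multiplicity, starting from $e_0=(2a)^{-1/2}$. Put $\lambda_k=a+m+n$. We call the modes of the first kind \textit{even} and those of the second kind \textit{odd}, according to their parity under $z\mapsto\bar z$. If $\omega=(B_k)$ are independent standard Brownian motions, we may take
\begin{equation}\label{e:radial}
h(z)=\sum_ke_k(z)\,B_k(|z|^{-2\lambda_k}).
\end{equation}
Indeed, for $|z|<|w|$ the covariance of the right-hand side is
\[ \frac{|w|^{-2a}}{2a}\sum_{m,n}c_mc_n(z/w)^m(\bar z/\bar w)^n=\frac{|z-w|^{-2a}}{2a}, \]
and the series is dominated by a multiple of the locally integrable function $(|w|-|z|)^{-2a}$. We refer to $(B_k(r^{-2\lambda_k}))_k$ as $\omega$ \textit{at radius} $r$. Subtracting a level from $h$ only changes the starting point of $B_0$. Passing to $\rho^ah(\rho\,\cdot)$ amounts to Brownian scaling.

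\subsection{Cameron--Martin shifts}\label{s:cm}
Let $X$ be a Gaussian element and $v$ a vector in its Cameron--Martin space. Then $X=X^\perp+N_vv/\|v\|^2$, where $N_v$ is linear in $v$, has law $\mathcal N(0,\|v\|^2)$, and is independent of $X^\perp$. The law of $X+v$ has density $\exp(N_v-\|v\|^2/2)$ with respect to that of $X$. Consequently, for every event $\mathcal A$,
\begin{equation}\label{e:cm}
\P[X+v\in\mathcal A]\le e^{\|v\|^2/2}\,\P[X\in\mathcal A]^{1/2},\qquad|\P[X+v\in\mathcal A]-\P[X\in\mathcal A]|\le\|v\|.
\end{equation}

Every $v\in C_c^\infty(\R^2)$ has a \textit{lift} $\bar v$, which is a shift of $\omega$ that adds $v$ to $h$. To define it, expand $v$ in a Fourier series in the angle $\vartheta$. The term $v_m(r)\cos m\vartheta$ is produced by adding $\sqrt{2a/c_m}\,r^{-m}v_m(r)$, at radius $r$, to the even mode with indices $(m,0)$. The sine terms use the odd modes in the same way. The squared Cameron--Martin norm of this shift is
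\[ \frac{a}{c_m(a+m)}\int_0^\infty(rv_m'-mv_m)^2\,r^{2a-1}\,dr . \]
The prefactor is at most one, because $c_0=1$ and $c_m\ge a/m$. Writing $\|\cdot\|_{\mathcal H}$ for the Cameron--Martin norm of $h$, we conclude that
\begin{equation}\label{e:lift}
\|v\|_{\mathcal H}^2\le\|\bar v\|^2\le C\int|\nabla v|^2|z|^{2a}\,dz .
\end{equation}
The lift is local: if $v$ vanishes on the circle of radius $r$, then $\bar v$ vanishes at radius $r$. If $v$ is odd on that circle, then the even modes of $\bar v$ vanish there.

\smallskip
If $v=1$ within distance one of the quads and $\phi\in\M_1$, then $T_f(\Q)$ is the sum of $N_v/\|v\|_{\mathcal H}^2$ and an independent variable. So its density is at most $\|v\|_{\mathcal H}\le C$, as claimed earlier.

\subsection{Shells}
The \textit{shell at scale} $\rho$ consists of $\omega$ at the radii in $[\rho,20\rho]$. For the unit shell, let $b=e_0B_0(20^{-2a})$ and let $\P_b$ denote the law conditioned on $b$. On $B(20)$ we have $h=b+h^\circ$, where $h^\circ$ is independent of $b$ and has covariance $(2a)^{-1}(|x-y|^{-2a}-20^{-2a})$. We use the same notation for other shells after rescaling them to unit size. The next lemma transfers estimates from $\hat h=h-h(q)$ to $\P_b$.

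\begin{lemma}\label{l:transfer}
For all $M,\delta>0$ there is a $\delta'>0$ with the following property. If the event $\mathcal A$ is determined by the field on $\A(2,19)$ and $\P[\hat h\in\mathcal A]\le\delta'$, then $\P_b[h\in\mathcal A]\le\delta$ for all $|b|\le M$.
\end{lemma}

\begin{proof}
We have $h^\circ=\hat h+h^\circ(q)$ and $\operatorname{Var}[h^\circ(q)]\le C$. So for every $M'>0$,
\[ \int_0^1\P_s[h\in\mathcal A]\,ds\le C/M'^2+\int_{-M'}^{M'+1}\P[\hat h+s\in\mathcal A]\,ds . \]
Let $v$ be equal to one on $\A(2,19)$ and supported inside $\A(1,20)$. Its lift changes neither $b$ nor $h(q)$. Applying \eqref{e:cm} to multiples of $v$, we see that the last integral is at most $C_{M'}\sqrt{\delta'}$, and that $\P_b[h\in\mathcal A]\le C_M\P_s[h\in\mathcal A]^{1/2}$ for $s\in[0,1]$. Choose $M'$ large and then $\delta'$ small.
\end{proof}

\begin{lemma}[Decoupling of shells]\label{l:decouple}
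Let $\mathcal A_1,\dots,\mathcal A_n$ be determined by shells at distinct scales of the form $100^{-j}\rho$. If $\P_b[\mathcal A_i]\le\delta$ for all $i$ and all $b$, then $\P[\bigcap_i\mathcal A_i]\le\delta^{n/2}$.
\end{lemma}

\begin{proof}
For $k\ge1$ the process $s\mapsto e^{-\lambda_ks}B_k(e^{2\lambda_ks})$ is a stationary Ornstein--Uhlenbeck process of rate at least one. Let $Y_j$ be a linear functional of these modes in the shell at scale $100^{-j}\rho$. By the Markov property, $Y_i$ and $Y_j$ have correlation at most $20\cdot100^{-|i-j|}$ for $i\ne j$. Hence $\operatorname{Var}[\sum Y_j]\le2\sum\operatorname{Var}[Y_j]$.

\smallskip
For jointly Gaussian blocks with this property, $\E[\prod G_j]\le\prod\E[G_j^2]^{1/2}$ for all non-negative functions $G_j$ of the individual blocks \cite[Theorem 1]{cdp15}. The infinite-dimensional case follows by martingale approximation. So
\[ \P\Big[\bigcap_i\mathcal A_i\,\Big|\,B_0\Big]\le\prod_i\P[\mathcal A_i\,|\,B_0]^{1/2}. \]
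Each factor depends only on $B_0$ in its own shell. We integrate from the innermost shell outwards, using the Markov property of $B_0$ and Jensen's inequality.
\end{proof}

\section{The size of the near-critical window}\label{s:window}

In this section we prove Proposition \ref{p:window}. Throughout, $\phi\in\M_1$.

\subsection{A two-arm estimate}
Here we use a second representation of $h$. For a white noise $\mathcal W$ on $\R^2\times(0,\infty)$ and $k\in\Z$, let
\[ h_k(x)=\gamma_a\int_{2^{-k-1}}^{2^{-k}}\int_{\R^2}t^{-a-3/2}\,q\Big(\frac{x-y}t\Big)\,\mathcal W(dy,dt),\qquad\gamma_a^{-2}=2a\int_0^\infty s^{2a-1}(q\star q)(s,0)\,ds . \]
Then $\sum_kh_k$ has the law of $h$, and $\gamma_a$ is bounded above and below. The $h_k$ are independent and smooth, and $h_k$ has the law of $2^{ak}h_0(2^k\cdot)$. Put $f_k=\phi\star h_k$ and $F_j=\sum_{k\ge j}f_k$.

\smallskip
Each $F_j$ is stationary and isotropic with non-negative covariance, so it is positively associated \cite{p82}. K\"ohler-Schindler and Tassion \cite{kt23} proved that for each $\lambda\ge1$ there is an increasing homeomorphism $\Upsilon_\lambda$ of $[0,1]$ with the following property. In any positively associated bond percolation having the symmetries of $\Z^2$, the probability of crossing a rectangle of aspect ratio $\lambda$ the long way is at least $\Upsilon_\lambda$ of the probability of crossing it the short way. We apply this to the edges of a fine lattice on which $F_j\le\ell$, and let the mesh tend to zero. Using the continuity of $F_j$ and right-continuity in $\ell$, we get
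\begin{equation}\label{e:rsw}
\P\big[T_{F_j}([0,\lambda r]\times[0,r])\le\ell\big]\ge\Upsilon_\lambda\big(\P[T_{F_j}([0,r]^2)\le\ell]\big).
\end{equation}
By duality, the threshold of a square has a symmetric law.

\begin{lemma}\label{l:twoarm}
There are absolute constants $C$ and $\eta\in(0,1)$ such that, for $F\in\{f,F_0\}$, $\ell\in\R$ and $\eps\le r\le\rho\le1$,
\[ \P\big[\A(r,\rho)\text{ contains no circuit in }\{F\ne\ell\}\big]\le C(r/\rho)^\eta . \]
\end{lemma}

\begin{proof}
Consider the even integers $j$ with $10r\le2^{-j}\le\rho/2$, and let $n$ be their number. Put $A_j=\A(2^{-j},2^{1-j})$, and let $U_j$ be the restriction of $F-F_j$ to $\bar B(2^{1-j})$. The fields $F_j|_{A_j}$ and $U_j$ depend respectively on the noise in
\[ \{t\le2^{-j},\ 0.8\le2^j|y|\le2.2\}\qquad\text{and}\qquad\{t>2^{-j},\ |y|\le2.1\cdot2^{-j}+t/10\}. \]
Each set of the first kind is disjoint from all the other sets of either kind. So the fields $F_j|_{A_j}$ are independent of each other and of the whole family $(U_j)$.

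\smallskip
The variables $G_k=2^{-k(1+a)}\|\nabla h_k\|_{\infty,B(3\cdot2^{-k})}$ are i.i.d., with Gaussian tails uniformly in $a$, and
\[ 2^{-aj}\|U_j-U_j(0)\|_\infty\le2\sum_{k<j}2^{k-j}G_k . \]
The sum of the right-hand side over $j$ is a combination of the $G_k$ whose coefficients are at most $2$ and sum to $2n$. It is thus at most $Cn$ with probability at least $1-e^{-n}$. On this event, at least half of the indices satisfy $\|U_j-U_j(0)\|_\infty\le K2^{aj}$, where $K=2C$.

\smallskip
By \eqref{e:rsw} and positive association, $A_j$ contains a circuit in $\{F_j<2^{aj}\}$ with probability at least $c$. Adding a constant to the noise on $B(3\cdot2^{-j})\times(2^{-j-1},2^{-j}]$ shifts $F_j$ by a constant on $A_j$, and a shift of size $(K+1)2^{aj}$ has bounded Cameron--Martin norm. By \eqref{e:cm}, there is a circuit in $\{F_j<-K2^{aj}\}$ with probability at least $c'$. By symmetry the same holds for $\{F_j>K2^{aj}\}$.

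\smallskip
Now condition on $(U_j)$, and in each $A_j$ ask for the circuit whose sign is that of $U_j(0)-\ell$. This shows that the probability in the lemma is at most $e^{-n}+(1-c')^{n/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:window}}
Let $D$ be a square and $T=T_{F_0}(D)$. It suffices to prove that
\begin{equation}\label{e:square}
\E|T|\le C_D .
\end{equation}
Indeed \eqref{e:rsw} and symmetry then show that any fixed axis-parallel rectangle is crossed the long way by each of $\{F_0<K\}$ and $\{F_0>-K\}$ with probability close to one, when $K$ is large. Finitely many such crossings produce the required paths and circuits. Moreover
\[ f-h(q)-F_0=\sum_{k<0}(f_k-h_k(q))-\sum_{k\ge0}h_k(q), \]
and the expected sup-norm of this on a fixed ball is at most $C\sum_{k<0}2^k+C\sum_{k\ge0}2^{(a-1)k}\le C$.

\smallskip
Choose $N$ with $\eps\le2^{-N}<2\eps$. We split the noise into independent coordinates $i=(k,S)$, where $0\le k\le N$ and $S$ is a dyadic square of side $2^{-k}$. The coordinate $i$ is the noise in $S\times(2^{-k-1},2^{-k}]$ if $k<N$, and in $S\times(0,2^{-N}]$ if $k=N$. Its contribution $Y_i$ to $F_0$ is supported in the $2^{1-k}$-neighbourhood $S^+$ of $S$, so only finitely many coordinates matter. The pointwise standard deviation of $Y_i$ is at most $\sigma_k$, where $\sigma_k=C2^{ak}$ for $k<N$, and $\sigma_N=\eps^{-20a}$ by Lemma \ref{l:sup}.

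\smallskip
\textit{Influences.} Let $T^{(i)}$ be the threshold after replacing $Y_i$ by an independent copy $Y_i'$. Interpolate by $Y_i\cos s+Y_i'\sin s$, whose derivative in $s$ is an independent copy of $Y_i$. With $\mu$ the derivative of $T$, this gives $\E|T-T^{(i)}|\le\frac\pi2\sigma_k\E[\mu(S^+)]$. Since $\mu$ is a probability measure,
\begin{equation}\label{e:infl}
\sum_S\E|T-T^{(k,S)}|\le C\sigma_k .
\end{equation}

\textit{An exploration.} Let $X$ be the union of the horizontal and vertical segments across $D$ through an independent uniform point. Let $\mathcal C$ be the component of $X\cup(\{F_0=0\}\cap D)$ containing $X$. To \textit{visit} a closed dyadic square of side $2^{-N}$ is to reveal all coordinates that affect $F_0$ on it. We first visit the squares meeting $X$. We then repeatedly visit any square meeting the part of $\mathcal C$ that is connected to $X$ within the visited squares. This visits exactly the squares that meet $\mathcal C$.

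\smallskip
We claim that two realisations $F,F'$ giving the same revealed information cannot satisfy $T_F(D)<0<T_{F'}(D)$. Otherwise there would be a left-right path in $\{F<0\}$ and a top-bottom path in $\{F'>0\}$. They meet each other, and they meet $X$ at points $p,p'$ with $F(p)<0<F'(p')=F(p')$. The zero set of $F$ separates $p$ from $p'$ in $D$, and by unicoherence so does one of its components. That component meets $X$, so both $F$ and $F'$ vanish on it. The two paths therefore avoid it, although their union joins $p$ to $p'$. This proves the claim.

\smallskip
Let $\delta_i$ be the probability that $i=(k,S)$ is revealed. If it is, then $\mathcal C$ comes within $C2^{-k}$ of the centre $z$ of $S$. So either $X$ comes within $2^{-k/2}$ of $z$, or $\A(z;C2^{-k},2^{-k/2})$ has no circuit in $\{F_0\ne0\}$. By Lemma \ref{l:twoarm},
\[ \delta_i\le C_D2^{-k\eta/2}. \]

\textit{The OSSS argument} \cite{osss05}. Let $\mathcal F$ be the information revealed, including $X$. Let $T_t$ be the threshold after resampling the first $t$ revealed coordinates, and $T_\infty$ the threshold after resampling all revealed coordinates. Given $X$ and the first $t-1$ answers, the configuration defining $T_{t-1}$ has the original law, and the next coordinate to be revealed is known. Hence
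\[ \E|T-T_\infty|\le\sum_i\delta_i\,\E|T-T^{(i)}|. \]
Also $T_\infty$ is independent of $\mathcal F$ and has mean $\E T=0$. By the claim, $T$ does not take both signs given $\mathcal F$. Using \eqref{e:infl},
\[ \E|T|=\E\big|\E[T-T_\infty\,|\,\mathcal F]\big|\le C_D\Big(\sum_{k\ge0}2^{k(a-\eta/2)}+\eps^{\eta/2-20a}\Big). \]
This proves \eqref{e:square} with $a_1=\eta/100$. \qed

\section{Local uniqueness and continuity in the quad}\label{s:clean}

In this section we show that most circles contain no four-arm point, and we prove Proposition \ref{p:cont}. Throughout, $a\le a_1$, $\phi\in\M_2$, $\hat f=f-h(q)$ and $O=\{\hat f<0\}$.

\subsection{Counting components}
Fix a disc $D=\bar B(z_0,4\varrho)\subset\A(2.5,18.5)$. For $s\in[1,3]$ let $Z_s(O)$ be the number of path components of $O\cap D$ that meet both $\partial D$ and $\bar B(z_0,s\varrho)$. Enlarging $O$ inside $B(z_0,s\varrho)$ can only merge these components, so it cannot increase $Z_s$. For $m\ge1$ and $\kappa>0$ put
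\[ \Lambda=\min\{Z_s/m,1\},\qquad\Inf_z=\Lambda\big(O\setminus B(z,\kappa)\big)-\Lambda\big(O\cup\bar B(z,\kappa)\big). \]

\begin{lemma}\label{l:inf}
If $\kappa\ge\eps$ and $\Omega$ is a disc centred at $z_0$ of radius less than $s\varrho-6\kappa^{9/10}$, then $\int_\Omega\E[\Inf_z]\,dz\le C\kappa^{5/4}$, with $C$ absolute.
\end{lemma}

\begin{proof}
Consider the scales $r=100^{-j}\kappa^{9/10}\ge\kappa$ with $j\ge0$. Let $\tau_-=\inf_\gamma\max_\gamma\hat f$ and $\tau_+=\sup_\gamma\min_\gamma\hat f$, where $\gamma$ ranges over circuits in $\A(z;2r,3r)$. Call $r$ \textit{narrow} if $\tau_--\tau_+<Kr^{-a}$. This event is unchanged by adding a constant to the field, so its $\P_b$-probability does not depend on $b$. We apply Proposition \ref{p:window} at each scale, and Lemma \ref{l:decouple} around $z$. For a large absolute $K$, some scale is narrow with probability at least $1-C\kappa^2$.

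\smallskip
Let $v_z=Kr^{-a}\zeta((\cdot-z)/r)$, where $\zeta\ge0$ is a fixed bump equal to one on $B(4)$ and supported in $B(5)$. By scaling, $\sigma:=\|v_z\|_{\mathcal H}\le C$. A circuit around $z$ on which the field has constant sign makes $Z_s$ insensitive to changes inside it. So if $\Inf_z>0$ then $\tau_+\le0\le\tau_-$. If moreover $r$ is narrow, then subtracting $v_z$ from $h$ creates a negative circuit, and adding $v_z$ creates a positive one. Regard $\Lambda$ as a function of $h$. By monotonicity, if $r$ is narrow then
\[ \Inf_z\le\Lambda(h+v_z)-\Lambda(h-v_z), \]
and the right-hand side is always non-negative.

\smallskip
Condition on everything but the standard normal variable $N=N_{v_z}/\sigma$, whose density we denote by $\mathsf n$. Then $\Lambda$ is a non-decreasing function of $N$ with values in $[0,1]$, and
\[ \E[\Lambda(N+\sigma)-\Lambda(N-\sigma)]=\int\P[|N-t|\le\sigma]\,d\Lambda(t)\le2\sigma\int e^{\sigma|t|}\mathsf n(t)\,d\Lambda(t). \]
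We have $e^{\sigma|t|}\mathsf n(t)\le\kappa^{-1/20}\mathsf n(t)+C\kappa^2$ and $\int\mathsf n\,d\Lambda=\E[N\Lambda]$. Hence
\[ \E[\Lambda(h+v_z)-\Lambda(h-v_z)]\le2\kappa^{-1/20}\E[N_{v_z}\Lambda]+C\kappa^2 . \]
The gradient of $v=\int_\Omega v_z\,dz$ is at most $Cr^{1-a}$ and is supported on a set of area $Cr$. So \eqref{e:lift} gives
\[ \int_\Omega\E[N_{v_z}\Lambda]\,dz=\E[N_v\Lambda]\le\|v\|_{\mathcal H}\le Cr^{3/2-a}. \]
Summing over $r\le\kappa^{9/10}$ completes the proof.
\end{proof}

\begin{lemma}\label{l:number}
For all $\varrho,\delta>0$ there is an $m$ such that $\P[Z_1(O)\ge m]\le\delta$.
\end{lemma}

\begin{proof}
We begin with a crude bound. The count $Z_3$ is at most one plus the number of zeros of $\hat f$ on $\partial D$. As in Section \ref{s:cm}, on $D$ the field $\hat f$ is the sum of a Gaussian constant of bounded density and an independent field. The area formula and \eqref{e:var} then give
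\[ \E Z_3\le1+C\int_{\partial D}\E|\nabla f|\le\eps^{-31}. \]
So $Z_3\le\eps^{-40}$ outside an event of probability at most $\eps$.

\smallskip
Put $s_i=3-2/i$. If $Z_1>2^{i_0}$ and $Z_3\le\eps^{-40}$, then there is an $i\ge i_0$ with $2^i<\eps^{-40}$ such that
\begin{equation}\label{e:doubling}
Z_{s_i}>2^i\qquad\text{and}\qquad Z_{s_{i+1}}\le2^{i+1}.
\end{equation}
Apply Lemma \ref{l:inf} with $s=s_{i+1}$, $m=2^{i+1}$, $\kappa=2^{-i/40}$, and $\Omega$ of radius $\varrho(s_i+s_{i+1})/2$. This is allowed if $i_0$ is large in terms of $\varrho$.

\smallskip
Each component counted by $Z_{s_i}$ crosses $\Omega\setminus B(z_0,s_i\varrho)$. It therefore meets $B(z,\kappa)$ for a set of $z\in\Omega$ of area at least $c\kappa/i^2$. If $n$ of these components meet $B(z,\kappa)$, then $\Inf_z\ge(n-1)/m$ on the event \eqref{e:doubling}. So on that event
\[ \int_\Omega\Inf_z\,dz\ge c\kappa/(2i^2)-C2^{-i}\ge c'\kappa/i^2 . \]
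By Markov's inequality, \eqref{e:doubling} has probability at most $Ci^22^{-i/160}$. Sum over $i\ge i_0$ and take $i_0$ large.
\end{proof}

\subsection{Clean circles}
A \textit{crossing component} of a set in an annulus is a component of their intersection that meets both boundary circles. We say that a circle is \textit{$(\kappa,\kappa')$-clean} for $F$ if, for every $z$ on the circle, each of $\{F<0\}$ and $\{F>0\}$ has at most one crossing component in $\A(z;\kappa,\kappa')$.

\begin{lemma}\label{l:clean}
Let $\kappa'\le1/4$ and $\delta>0$. For every sufficiently small fixed $\kappa$, the following holds with probability at least $1-\delta$: the set of $s\in[3,18]$ for which $\partial B(s)$ is not $(\kappa,\kappa')$-clean for $\hat f$ has measure at most $1/10$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $O$. Put $\varrho=\kappa'/5$ and cover $\A(3,18)$ by finitely many discs $B(z_0,\varrho/4)$. Let $\mathcal B$ be the set of $z\in B(z_0,\varrho/4)$ for which $O$ has two crossing components in $\A(z;\kappa,\kappa')$. For such $z$, two of the components counted by $Z_1(O\setminus B(z,\kappa))$ touch $\partial B(z,\kappa)$.

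\smallskip
Define $\Inf$ with $s=1$ and radius $2\kappa$. On the event $\{Z_1<m\}$ we then have $\Inf_{z'}\ge1/m$ for all $z'$ within $\kappa$ of $\mathcal B$. The set of such $z'$ has area at least $c\kappa$ times the measure of $\{|z|:z\in\mathcal B\}$. By Lemma \ref{l:inf}, the expectation of this measure on $\{Z_1<m\}$ is at most $Cm\kappa^{1/4}$. Choose $m$ by Lemma \ref{l:number}, and then take $\kappa$ small.
\end{proof}

\subsection{Proof of Proposition \ref{p:cont}}
We pass from $Q^{-\delta}$ to $Q^\delta$ by moving one side at a time. Thresholds have no atoms. So by duality and symmetry it suffices to bound the probability that $T_f(Q')<\ell<T_f(Q'')$, where
\[ Q'=\Psi([x_0,x_1]\times I),\qquad Q''=\Psi([x_0,x_1+2\delta]\times I). \]
On this event a left-right path of $Q'$ in $\{f<\ell\}$ ends at some point $p$, and a top-bottom path of $Q''$ in $\{f>\ell\}$ passes within $C\delta$ of $p$. Fix $\kappa>0$. By Lemma \ref{l:twoarm}, for small $\delta$ the probability that this happens with $p$ within $\kappa$ of a corner is at most $C\kappa^\eta$.

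\smallskip
Cover the rest of the right side by finitely many discs $B(z_0,\varrho/2)$, with $\varrho$ small in terms of $\kappa$ and $\Psi$. Let $\mathcal A$ be the event that the above happens with $p\in B(z_0,\varrho/2)$. Let $H$ be the first coordinate of $\Psi^{-1}$, and $e$ the unit vector along $\nabla H(z_0)$. Let $\mathcal A_t$ be the translate of $\mathcal A$ by $te$. It has the same probability as $\mathcal A$.

\smallskip
Suppose that $|t|\le\varrho/2$ and $\mathcal A_t$ occurs. Consider the component of $p$ in $\{f<\ell\}\cap\bar B(z_0,4\varrho)$. It is counted by $Z_1=Z_1(\{f<\ell\})$, and it does not reach the right side of $Q''+te$. So the supremum of $H(\cdot-te)$ over it lies in $[x_1,x_1+2\delta]$. For a given component this supremum decreases in $t$ at a rate bounded below. Hence the set of $t$ for which $\mathcal A_t$ occurs has measure at most $C\delta Z_1$. Averaging over $t$,
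\[ \P[\mathcal A]\le\P[Z_1\ge m]+Cm\delta/\varrho . \]
For fixed $a$, the variable $Z_1$ is tight as $\eps\to0$. This follows from stationarity and Lemmas \ref{l:number} and \ref{l:transfer}, after integrating over $b$. Let $\eps\to0$, $\delta\to0$, $m\to\infty$ and $\kappa\to0$, in this order. \qed

\section{Irrelevance of the kernel}\label{s:gates}

In this section we prove Proposition \ref{p:irr}. The first two subsections concern a single shell, rescaled to unit size, in the following setting. We take $a\le a_1$, $\phi\in\M_2$ and $F=\phi\star h$. The motion $B_0$ has an arbitrary starting point, so that the level of interest is zero. We let
\[ F'=F+\chi\cdot(\psi\star h), \]
where $\chi$ and $\psi$ are smooth, isotropic and supported in $B(1/4)$. Each quad either contains $B(20)$ or is disjoint from it. We assume that zero is a regular value of the finitely many fields considered below, and of their restrictions to circles of integer radius. By Sard's theorem this holds almost surely, for almost every starting point of $B_0$.

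\subsection{Gates and the involution}
Put $t_k=11^{-2\lambda_k}$ and $t_k'=10^{-2\lambda_k}$. Define $\iota\omega$ by replacing each even mode, for $t\ge t_k$, by
\[ -B_k(t)+2\,\frac{(t_k'-t)_+}{t_k'-t_k}\,B_k(t_k), \]
and leaving everything else unchanged. Then $\iota$ is an involution. It does not alter $\omega$ at radii at least $11$, and inside $B(10)$ it replaces $h(z)$ by $-h(\bar z)$. Writing $F^\iota$ for the field built from $\iota\omega$, we have
\begin{equation}\label{e:flip}
F^\iota(z)=F(z)\ \text{ for }|z|\ge12,\qquad F^\iota(z)=-F(\bar z)\ \text{ for }|z|\le9,
\end{equation}
and the same holds for $F'$. Define
\[ J=\sum_{k\text{ even}}\frac{B_k(t_k)B_k(t_k')}{t_k'-t_k}, \]
the sum being over the even modes. The terms with $k\ge1$ have $L^1$-norm at most $C(10/11)^{\lambda_k}$. Under $\P_b$ the remaining term has $L^1$-norm at most $C(1+b^2)$, because $t_0'-t_0\ge ca$ and $e_0^2=1/(2a)$. Thus
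\begin{equation}\label{e:J}
\E_b|J|\le C(1+b^2).
\end{equation}

Given $\omega$ at radii at least $11$, the map $\iota$ is a reflection of the increments followed by a shift. The squared norm of the shift is $4\sum B_k(t_k)^2/(t_k'-t_k)$, which is almost surely finite. The Cameron--Martin formula gives
\begin{equation}\label{e:rn}
\E[G\circ\iota]=\E[Ge^{-2J}]
\end{equation}
for bounded $G$, and the same holds under $\P_b$. Note also that $J\circ\iota=-J$.

\smallskip
Say that $F$ is \textit{standard} if the following hold:
\begin{itemize}
\item Each open quadrant contains a path crossing $\A(7,14)$, called a \textit{spoke}. On the spokes, $F>0$ in the first and third quadrants and $F<0$ in the other two.
\item In each of the \textit{collars} $\A(7,9)$ and $\A(12,14)$, the set $\{F<0\}$ has exactly two crossing components.
\end{itemize}
The shell is a \textit{gate} if both $F$ and $F^\iota$ are standard. Define the weight
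\[ \mathsf w=\id_{\{\text{gate}\}}\min\{1,e^{-2J}\}. \]
It is determined by the shell, and \eqref{e:rn} gives
\begin{equation}\label{e:balance}
\E[\mathsf w\cdot G\circ\iota]=\E[\mathsf w\,G].
\end{equation}

\begin{lemma}[Sign reversal]\label{l:sign}
Let $\Delta=\id_{\{T_F(\Q)<0\}}-\id_{\{T_{F'}(\Q)<0\}}$. If the shell is a gate, then $\Delta\circ\iota=-\Delta$.
\end{lemma}

\begin{proof}
Let $F$ be standard. The positive spokes divide $\A(7,14)$ into two sectors, and each collar has one negative crossing component in each sector. Put $I(F)=1$ if the two components in the inner collar are connected in $\{F<0\}\cap\bar B(9)$, and $I(F)=0$ otherwise.

\smallskip
Consider an excursion of a negative path inside $B(14)$ that enters $B(12)$. It begins and ends with a crossing of the outer collar. If these crossings lie in the same sector, the excursion can be replaced by a path within the collar. Otherwise the excursion changes sector, which it can only do by entering $B(7)$. Then one of its sub-excursions in $B(9)$ begins and ends with crossings of the inner collar in different sectors, and so $I(F)=1$. Conversely, if $I(F)=1$ then the negative spokes connect the two components of the outer collar. It follows that
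\[ \id_{\{T_F(\Q)<0\}}=\Pi_0+\Pi_1I(F), \]
where $\Pi_0$ and $\Pi_1$ depend only on $F$ outside $B(12)$. Hence $\Delta=\Pi_1(I(F)-I(F'))$.

\smallskip
By \eqref{e:flip}, $\iota$ preserves $\Pi_1$. Also, $I(F^\iota)=1$ exactly when the two positive crossing components of $F$ in the inner collar are connected in $\bar B(9)$. By planarity this is incompatible with $I(F)=1$.

\smallskip
Suppose that $I(F)=0$. Since zero is a regular value, a nodal arc separates the two negative components in $\bar B(9)$, and so does a positive path running alongside it. This path meets $\bar B(7)$, since both negative components do. It therefore begins and ends with positive crossings of the collar. These lie in different components, because the endpoints of the path alternate with the two negative components on $\partial B(9)$. So $I(F^\iota)=1$.

\smallskip
We have shown that $I(F^\iota)=1-I(F)$. The same holds for $F'$, and the lemma follows.
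\end{proof}

\subsection{Inserting a gate}
Let $E(Q)$ be the event that zero lies strictly between $T_F(Q)$ and $T_{F'}(Q)$. This event is very rare. The point of the next lemma is that a condition on the shell alone, of probability close to one, allows us to insert a gate while preserving $E(Q)$.

\begin{lemma}[Surgery]\label{l:surgery}
For every $\delta>0$ there are a constant $M$ and a finite family $\mathcal V$ of smooth functions supported in $\A(2,19)$, both depending only on $\delta$, with the following property. There is an event $\Good$, determined by the shell, with $\P_b[\Good]\ge1-\delta$ for all $b\in\R$. For every $\omega\in\Good\cap E(Q)$ there is a $v\in\mathcal V$ such that
\[ \omega+\bar v\in E(Q),\qquad\mathsf w(\omega+\bar v)\ge1/M,\qquad|N_{\bar v}(\omega)|\le M . \]
\end{lemma}

\begin{proof}
We need two definitions. Say that $F$ is \textit{$(\kappa,K)$-tame} if, for every grid point $y\in\frac\kappa{10}\Z^2\cap\A(2.5,18.5)$, the thin annulus $\A(y;\kappa,1.01\kappa)$ contains a circuit in $\{F<K\}$ and a circuit in $\{F>-K\}$. Circuits around distinct grid points at distance at most $\kappa$ must intersect. So if we choose a circuit around each grid point within $\kappa/10$ of a curve, their union is connected. We call it a \textit{chain} along the curve.

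\smallskip
Next, fix a smooth partition of unity subordinate to the discs $B(y,\kappa)$, $y\in\kappa\Z^2$, and symmetric under $z\mapsto\bar z$. For $S\subset\A(3,18)$ let $\zeta_S^\kappa$ be the sum of its elements with $\operatorname{dist}(y,S)\le4\kappa$. For given $\kappa$ there are finitely many such functions. For small $\eps$, the function $\phi\star\zeta_S^\kappa$ equals one within $2\kappa$ of $S$ and vanishes beyond distance $6\kappa$.

\smallskip
\textit{Step 0: the good event.} By Proposition \ref{p:window} and Lemma \ref{l:transfer}, there is an $M_0$ such that for $|b|>M_0$ the annulus $\A(3,4)$ contains a circuit in $\{F\ne0\}$ with $\P_b$-probability at least $1-\delta$. For such $b$ we take this to be the event $\Good$. It is disjoint from $E(Q)$, which forces paths of both signs to cross the annulus (see Step 1).

\smallskip
For $|b|\le M_0$, let $\Good$ be the intersection of the following events.
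\begin{enumerate}
\item[(G1)] $|J|\le M_1$.
\item[(G2)] There are $s\in[3,4]$ and $s'\in[17,18]$ such that $\partial B(s)$ and $\partial B(s')$ are both $(\kappa_1,1/4)$-clean and $(\kappa_2,\kappa_1/4)$-clean for $F$.
\item[(G3)] $F$ and $F^\iota$ are $(\kappa_3,K_1)$-tame, where $\kappa_3=10^{-4}\kappa_2$.
\item[(G4)] For every function $v_1=K_1(\zeta^{\kappa_3}_S-\zeta^{\kappa_3}_{S'})$, each of $[7.5,8.5]$ and $[12.5,13.5]$ contains the radius of a circle centred at $0$ that is $(10\kappa_4,1/4)$-clean for $F+\phi\star v_1$.
\item[(G5)] $F$ is $(\kappa_4,K_2)$-tame.
\item[(G6)] $|N_{\bar v}|\le M_2$ for all $v$ in the finite family $\mathcal V$ of functions $v_1+(K_1+K_2)\zeta^{\kappa_4}_{S''}$.
\end{enumerate}
We choose $M_1,\kappa_1,\kappa_2,K_1,\kappa_4,K_2,M_2$ in this order, with each $\kappa_i\le1/100$, so that each event fails with $\P_b$-probability at most $\delta/6$. For (G1) we use \eqref{e:J}. For (G2)--(G5) we use Proposition \ref{p:window} and Lemma \ref{l:clean}, transferred by Lemma \ref{l:transfer}. The field $F^\iota$ in (G3) is handled by \eqref{e:rn} on the event (G1), and the shifted fields in (G4) by \eqref{e:cm}. For (G6) we use \eqref{e:lift}.

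\smallskip
\textit{Step 1: separating the arms.} Let $\omega\in\Good\cap E(Q)$. Suppose that $T_F(Q)<0<T_{F'}(Q)$; the other case is the same with $F$ and $F'$ exchanged. Take a left-right path $\gamma_-$ in $\{F<0\}$ and a top-bottom path $\gamma_+$ in $\{F'>0\}$, simple and in general position. They cross an odd number of times, and only inside $B(1)$, since $F=F'$ elsewhere.

\smallskip
Let $p$ lie on a $(\kappa,\kappa')$-clean circle. Each excursion of $\gamma_+$ in $B(p,\kappa')$ that enters $B(p,\kappa)$ begins and ends in the same positive crossing component. So it can be replaced by a positive path in $\A(p;\kappa,\kappa')$. This does not change the intersections with $\gamma_-$.

\smallskip
Given two points $p,p'$ on one of the circles in (G2), we reroute in this way around $p$, with radii $(\kappa_1,1/4)$. If $|p-p'|>\kappa_1/2$, we then reroute around $p'$ with radii $(\kappa_2,\kappa_1/4)$. In both cases the resulting path avoids $B(p,\kappa_2)\cup B(p',\kappa_2)$.

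\smallskip
Some excursion of $\gamma_-$ in $B(s)$ crosses $\gamma_+$ an odd number of times. Call it the \textit{negative chord}, and reroute $\gamma_+$ around its two endpoints. Some excursion of the rerouted path in $B(s+\kappa_2/2)$ crosses the negative chord an odd number of times. Call it the \textit{positive chord}. Extending the negative chord radially to $\partial B(s+\kappa_2/2)$ creates no new crossings. So the arguments of the four endpoints alternate between the two chords.

\smallskip
On the outside, follow $\gamma_-$ from each of its ends until it first hits $\partial B(s')$. This gives two \textit{negative arms}. Reroute $\gamma_+$ around their tips, and follow it from each end until it first hits $\partial B(s'-\kappa_2/2)$. This gives two \textit{positive arms}. The radially extended negative arms, together with $B(s'-\kappa_2/2)$, separate the top of $Q$ from the bottom. So the arguments of these four tips also alternate. In both quadruples, consecutive arguments differ by at least $\kappa_2/40$.

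\smallskip
\textit{Step 2: building the spokes.} Join each endpoint of a chord to the tip of an arm of the same sign by a curve $r\mapsto re^{i\vartheta(r)}$. We take $\vartheta$ constant for $r\le5$ and for $r\ge16$. On $[6,15]$ the curve follows the diagonal of a quadrant of the appropriate sign. On $[5,6]$ and $[15,16]$ we interpolate linearly, preserving the cyclic order, with slope at most $4\pi$. Let $\Gamma_+$ and $\Gamma_-$ be the unions of the positive and of the negative curves.

\smallskip
Each $\Gamma_\pm$ is at distance at least $10\kappa_3$ from the curves, chord and arms of the opposite sign. For the curves this follows from the angular separation. The set $\Gamma_+$ is radially separated by $\kappa_2/2$ from the negative chord and arms. A point of $\Gamma_-$ is either within $3\kappa_2/4$ of one of its endpoints, whose $\kappa_2$-neighbourhood the positive chord and arms avoid, or is radially separated from them by $\kappa_2/4$.

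\smallskip
Add $v_1=K_1(\zeta^{\kappa_3}_{\Gamma_+}-\zeta^{\kappa_3}_{\Gamma_-})$ to $h$. The chords and arms keep their signs. By (G3) there is now a chain of the appropriate sign along each of the four curves. Each chain meets the corresponding chord and arm, because it contains small circuits around their endpoints. So $E(Q)$ still holds, and the chains provide four spokes.

\smallskip
\textit{Step 3: removing extra crossings.} In each collar, keep the two negative crossing components that contain those circuits of the negative chains which lie in the collar. Let $S''$ be the set of points of the two circles in (G4) that belong to any other negative crossing component of their collar. By cleanness, $S''$ is at distance at least $10\kappa_4$ from the kept components.

\smallskip
Add $v_2=(K_1+K_2)\zeta^{\kappa_4}_{S''}$ to $h$. This does not affect the kept components, the negative chains, the chords or the arms. It preserves the positive chains since $v_2\ge0$. So $E(Q)$ still holds. By (G5), each point of $S''$ is now surrounded by a small positive circuit. Any remaining negative crossing of a collar was already negative before this step, and it meets the circle from (G4) outside $S''$. It therefore lies in a kept component. Thus the new field is standard.

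\smallskip
\textit{Step 4: the reflected field.} Put $v=v_1+v_2$. On $\A(8.6,12.4)$ we have $v=v_1$, which is odd there. So adding $\bar v$ does not change $J$, and on $\A(8.7,12.3)$ the field built from $\iota(\omega+\bar v)$ is $F^\iota+\phi\star v_1$.

\smallskip
The field built from $\iota(\omega+\bar v)$ has a circuit of the required sign around each grid point $y$ of the chains along the diagonals. For $8.8\le|y|\le12.2$ this follows from (G3), and for the other $y$ from \eqref{e:flip} and Step 3. So it has four spokes. Its outer collar is the one obtained in Step 3. Its negative crossing components in the inner collar are the reflections of the positive ones obtained in Step 3. There are exactly two of these, since at a regular level the signs of crossing components alternate around an annulus.

\smallskip
Hence the shell of $\omega+\bar v$ is a gate, and $\mathsf w(\omega+\bar v)\ge e^{-2M_1}$. We take $M=\max\{M_2,e^{2M_1}\}$.
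\end{proof}

\subsection{Saddles near the boundary}
We return to the setting of Proposition \ref{p:irr}. Let $\partial_u$ be the $2\eps$-neighbourhood of $\bigcup_i\partial Q_i^{u_i}$.

\begin{lemma}\label{l:boundary}
We have $\int_U\E[\mu_u(\partial_u)]\,du\le C\eps^{1/4-20a}$.
\end{lemma}

\begin{proof}
Almost surely $\mu_u$ is the derivative of one of the thresholds $T(Q_i^{u_i})$, and this derivative does not depend on $u_j$ for $j\ne i$. A given point is within $2\eps$ of $\partial Q_j^{u_j}$ only for a set of $u_j$ of measure at most $C\eps$. So it suffices to treat a single quad. By duality it suffices to treat its left and right sides.

\smallskip
Let $0\le v\le1$ equal one within $3\eps$ of these sides and vanish beyond distance $4\eps$. By \eqref{e:lift} we can arrange that $\|v\|_{\mathcal H}\le C\eps^{-1/2}$. Put $\tilde v=\phi\star v$. Every left-right path of $Q^u$ contains a left-right path of $Q^{u-C\eps}$ on which $\tilde v=0$. So $T_{f-s\tilde v}(Q^u)\ge T_f(Q^{u-C\eps})$ for all $s\ge0$. By the second bound in \eqref{e:cm},
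\[ -\frac{d}{ds}\E[T_{f-s\tilde v}(Q^u)]\ge\E[\mu_u(\tilde v)]-Cs\eps^{-1/2}. \]
Integrating from $0$ to $s$,
\[ s\,\E[\mu_u(\tilde v)]\le\E[T_f(Q^u)-T_f(Q^{u-C\eps})]+Cs^2\eps^{-1/2}. \]
By Lemma \ref{l:sup}, the integral over $u$ of the first term on the right is at most $C\eps^{1-20a}$. Take $s=\eps^{3/4}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:irr}}
Let $\chi_x=\eps^{-8}q((\cdot-x)/\eps^4)$. Since $\theta$ is affine and $q$ is isotropic, $\theta=\int\theta(x)\chi_x\,dx$. Fix $u$, and drop it from the notation. Let $\mu^i$ be the derivative of $T(Q_i)$. We claim that there is an absolute $c_1>0$ such that, whenever $x$ is at distance at least $\eps$ from every $\partial Q_i$,
\begin{equation}\label{e:bulk}
\big|\E[\Theta'(T)\mu(\chi_x\xi)]\big|\le C\eps^{c_1}\sum_i\E[\mu^i(\chi_x|\xi|)]+C\eps .
\end{equation}
Granting this, we integrate over $x$ near the quads and over $u$. By Lemma \ref{l:sup} these points $x$ contribute at most $C\eps^{c_1-20a}+C\eps$. By Lemmas \ref{l:sup} and \ref{l:boundary} and the Cauchy--Schwarz inequality, the remaining $x$ contribute at most $C\eps^{1/8-30a}$. The proposition follows with $a_0=\min\{a_1,c_1/40,1/480\}$.

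\smallskip
To prove \eqref{e:bulk}, translate so that $x=0$, and put $f'=f+t\chi_0\xi$ with $t>0$. Then
\begin{equation}\label{e:levels}
\Theta(T_{f'}(\Q))-\Theta(T_f(\Q))=\int\Theta'(\ell)\Delta_\ell\,d\ell,\qquad\Delta_\ell=\id_{\{T_f(\Q)<\ell\}}-\id_{\{T_{f'}(\Q)<\ell\}}.
\end{equation}
Fix $\ell$ outside a null set, and absorb it into the starting point of $B_0$. This does not change $\xi$, because $\int\psi=0$. Let $E_i$ be the event that $\ell$ lies strictly between $T_f(Q_i)$ and $T_{f'}(Q_i)$. Almost surely $|\Delta_\ell|\le\sum_i\id_{E_i}$.

\smallskip
Consider the shells at the scales $100^{-j}\eps$, for $1\le j\le n=\lfloor\log_{100}(1/\eps)\rfloor$. These scales are at least $\eps^2$, so after rescaling each shell is in the setting of Lemmas \ref{l:sign} and \ref{l:surgery}. Let $\iota_j$, $\mathsf w_j$ and $\bar v_j$ be the corresponding involutions, weights and shifts.

\smallskip
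\textit{Cancellation.} The map $\iota_j$ does not change $\mathsf w_{j'}$ for $j'<j$. So \eqref{e:balance} and Lemma \ref{l:sign} give $\E[\Delta_\ell\,\mathsf w_j\prod_{j'<j}(1-\mathsf w_{j'})]=0$. Summing over $j$,
\begin{equation}\label{e:cancel}
|\E\Delta_\ell|=\Big|\E\Big[\Delta_\ell\prod_{j\le n}(1-\mathsf w_j)\Big]\Big|\le\sum_i\E\Big[\id_{E_i}\prod_{j\le n}(1-\mathsf w_j)\Big].
\end{equation}

\textit{Most shells are good.} Let $\Bad$ be the event that more than $n/2$ shells are not good. By Lemma \ref{l:decouple}, $\P[\Bad]\le2^n\delta^{n/4}$. We fix an absolute $\delta$ in Lemma \ref{l:surgery} for which this is at most $C\eps^{20}$. Then $M$ and $\mathcal V$ are absolute too.

\smallskip
Let $v\ge0$ be a radial bump equal to one on $B(2\eps^4)$ and supported in $B(3\eps^4)$, with $\|\bar v\|\le C$. Adding multiples of $\bar v$ changes neither the shells nor $\chi_0\xi$. Also $|f'-f|\le t\|\chi_0\xi\|_\infty\,\phi\star v$. Condition on everything but $N_{\bar v}$. By the monotonicity of thresholds, $E_i$ confines $N_{\bar v}/\|\bar v\|^2$ to an interval of length $2t\|\chi_0\xi\|_\infty$. This variable has bounded density, so by Lemma \ref{l:sup},
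\begin{equation}\label{e:bad}
\P[E_i\cap\Bad]\le Ct\,\E\big[\|\chi_0\xi\|_\infty\id_{\Bad}\big]\le Ct\,\eps^{-8-20a+10}\le Ct\eps .
\end{equation}

\textit{Counting gates.} Call the shell $j$ \textit{active} if $\mathsf w_j\ge1/M$. Let $\mathcal S_k$ be the event that $E_i$ occurs, exactly $k$ shells are active, and at least $n/2$ shells are good or active. The events $\mathcal S_k$ cover $E_i\setminus\Bad$.

\smallskip
For $j\le n$ and $v\in\mathcal V$, let $\mathcal S_{k,j,v}$ be the set of $\omega\in\mathcal S_k$ for which the shell $j$ is good but not active and $v$ satisfies the conclusions of Lemma \ref{l:surgery} in this shell. Each $\omega\in\mathcal S_k$ belongs to at least $n/2-k$ of these sets. The shift $\bar v_j$ changes no other shell. So it maps $\mathcal S_{k,j,v}$ into $\mathcal S_{k+1}\cap\{j\text{ is active}\}$. Since $|N_{\bar v_j}|\le M$ on $\mathcal S_{k,j,v}$, the Cameron--Martin formula gives
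\[ \P[\mathcal S_{k,j,v}]\le C\,\P[\mathcal S_{k+1}\cap\{j\text{ is active}\}]. \]
Summing over $j$ and $v$,
\[ (n/2-k)\,\P[\mathcal S_k]\le C|\mathcal V|\,(k+1)\,\P[\mathcal S_{k+1}], \]
with $C$ absolute. Hence there is an absolute $c>0$ such that $\P[\mathcal S_k]\le\frac12\P[\mathcal S_{k+1}]$ whenever $k+1\le2cn$. It follows that $\sum_{k\le cn}\P[\mathcal S_k]\le C2^{-cn}\P[E_i]$. On the other hand, if more than $cn$ shells are active then $\prod_j(1-\mathsf w_j)\le(1-1/M)^{cn}$. Combining these bounds with \eqref{e:cancel} and \eqref{e:bad}, we find an absolute $c_1>0$ such that
\[ |\E\Delta_\ell|\le C\eps^{c_1}\sum_i\P[E_i]+Ct\eps . \]

Finally, $\int\P[E_i]\,d\ell=\E|T_{f'}(Q_i)-T_f(Q_i)|$. We insert the last bound into the expectation of \eqref{e:levels}, divide by $t$, and let $t\to0$. By dominated convergence this gives \eqref{e:bulk}, and the proof is complete. \qed

\end{document}
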